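\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\sa}{sa}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\title{Edges of centrally symmetric polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the largest number of edges of a centrally symmetric $4$-polytope with $N$ vertices is $\frac38N^2+\Theta(N)$. This settles the asymptotic upper bound problem for centrally symmetric polytopes in its first open dimension, where the leading coefficient was known to lie between $\frac38$ and $\frac{15}{32}$.

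In every dimension $d\geq4$ we show that the maximum edge density converges, express the limit through a finite problem in linear algebra, and deduce that it is $1-\Theta(2^{-d})$. The same tools show that the maximum number of strictly antipodal pairs among $n$ points of $\R^3$ is $(\frac13+o(1))n^2$.
\end{abstract}

\section{Introduction}

McMullen's Upper Bound Theorem~\cite{McM} determines how many faces a polytope with a given dimension and number of vertices can have. In dimension four and above, every pair of vertices can span an edge. The corresponding problem for centrally symmetric polytopes goes back to Gr\"unbaum~\cite{Gru} and to McMullen and Shephard~\cite{MS}, and it has remained open even for edges in dimension four. The surveys~\cite{NovTale,NovICM} describe its history.

A polytope $P$ is \emph{centrally symmetric}, or \emph{cs}, if $P=-P$. We write $f_i(P)$ for the number of its $i$-faces. For even $N\geq 2d$, put
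\[M_d(N):=\max\{f_1(P): P\text{ is a cs $d$-polytope with $N$ vertices}\}.\]
Throughout, $n=N/2$. For $d\leq3$ the value of $M_d(N)$ follows from Euler's formula, so we assume $d\geq4$.

Our approach has parallels in the work of Hubard, Ndiaye and Sol\'e-Pi on crossing numbers~\cite[Sections 3 and 4]{HNS}. They observe that a dense complex with an antipodal symmetry contains many boundaries of cross polytopes, and that two antipodal spheres of complementary dimensions must meet in an antipodal pair. They also read crossings from the signs of a linear dependency, and group points according to their order type. Similar ideas appear here on the boundary of the polar polytope, where the forced intersections define an orientation of a graph.

We discuss three problems in turn:
\begin{itemize}
\item the face numbers of cs $4$-polytopes,
\item the edge density of cs polytopes in higher dimensions,
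\item and the number of strictly antipodal pairs in $\R^3$.
\end{itemize}

\subsection{Dimension four}

Gr\"unbaum~\cite{Gru} showed that a cs $4$-polytope with $12$ vertices cannot be \emph{$2$-neighborly}, meaning that some two non-antipodal vertices fail to span an edge. Barvinok and Novik~\cite{BN} used a volume argument to prove that
\begin{equation}\label{eq:BN}
M_d(N)\leq(1-2^{-d})\frac{N^2}{2}.
\end{equation}
They also introduced the symmetric moment curve, which gives $4$-polytopes of edge density $\frac23$. Barvinok, Lee and Novik~\cite{BLN1,BLN3} raised this density by placing the vertices in four clusters on the curve. The best bounds we are aware of (see~\cite{NovTale}) are
\[\frac34\cdot\frac{N^2}{2}-O(N)\leq M_4(N)\leq\frac{15}{16}\cdot\frac{N^2}{2}.\]
Our main result closes this gap.

\begin{theorem}\label{thm:four}
There is an absolute constant $C$ such that, for every even $N\geq8$,
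\[\left\lfloor\frac{3N^2}{8}\right\rfloor+\frac N2-4\leq M_4(N)\leq\frac{3N^2}{8}+CN.\]
\end{theorem}

In this dimension the edges control the remaining face numbers.

\begin{corollary}\label{cor:faces}
Among cs $4$-polytopes with $N$ vertices, the maximum number of $2$-faces is $\frac34N^2+O(N)$ and the maximum number of facets is $\frac38N^2+O(N)$.
\end{corollary}

\noindent\textbf{\em Remark:} Theorem~\ref{thm:four} has no analogue for triangulated spheres. Jockusch~\cite{Joc} constructed $2$-neighborly cs $3$-spheres with arbitrarily many vertices, and Novik and Zheng~\cite{NZ} extended his construction to all dimensions. Convexity enters our proof through the linear dependency among five vertices (Lemma~\ref{lem:gale}).

\medskip
We do not determine the exact value of $M_4(N)$, or the coefficient of its linear term.

\begin{question}
Is $M_4(N)=\frac38N^2+\frac12N+O(1)$?
\end{question}

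\subsection{Higher dimensions}

For large $d$ and $N\to\infty$, the constructions of Barvinok, Lee and Novik~\cite{BLN2} miss a fraction of order $3^{-d/2}$ of all pairs, whereas~\eqref{eq:BN} only forces a fraction $2^{-d}$. We reduce the problem to one that does not involve $N$.

A \emph{tangent system} of size $r$ in $\R^d$ is a list of pairs of vectors $(a_1,u_1),\ldots,(a_r,u_r)$ with the following two properties for all $i\neq j$. First, $a_i,u_i,a_j,u_j$ are linearly independent. Second, for each $\eps\in\{\pm1\}$ there is a linear functional $\theta=\theta_{ij}^\eps$ with
\begin{equation}\label{eq:system}
\theta(a_i)=1,\qquad\theta(a_j)=\eps,\qquad\theta(u_i)=\theta(u_j)=0,\qquad|\theta(a_k)|<1\quad\text{for }k\neq i,j.
\end{equation}
One should think of $a_i$ as the position of a short arc of vertices and of $u_i$ as its direction. Let $\omega_d$ be the largest size of a tangent system in $\R^d$.

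\begin{theorem}\label{thm:limit}
For every $d\geq4$ the limit $\pi_d:=\lim_{N\to\infty}M_d(N)/\binom N2$ exists, and
\[\pi_d=1-\frac1{2\omega_d}.\]
\end{theorem}

By Theorem~\ref{thm:four}, $\omega_4=2$. In higher dimensions we have the following estimates. The general lower bound rests on Novik's $2$-neighborly polytopes~\cite{NovAcute}.

\begin{proposition}\label{prop:omega}
We have $2^{d-4}+1\leq\omega_d\leq2^{d-1}$ for every $d\geq4$, and $\omega_5\geq5$. Consequently,
\[1-8\cdot2^{-d}<\pi_d\leq1-2^{-d}\qquad\text{and}\qquad\pi_5\geq\frac9{10}.\]
\end{proposition}

Thus the proportion of missing edges in~\eqref{eq:BN} is correct up to a factor of $8$. We do not know the exact value of $\omega_d$ for any $d\geq5$.

\subsection{Strictly antipodal pairs}

Two points $x,y$ of a finite set $X\subset\R^3$ are \emph{strictly antipodal} if some linear functional $\varphi$ satisfies $\varphi(x)>\varphi(z)>\varphi(y)$ for all $z\in X\setminus\{x,y\}$. Makai and Martini~\cite{MM} studied the maximum number $\sa(n)$ of such pairs in a set of $n$ points, and related it to Tur\'an-type theorems. A known configuration of three arcs gives $\sa(n)\geq\lfloor n^2/3\rfloor$. The best upper bound we are aware of is $(\frac25+o(1))n^2$, which follows from work of Csik\'os, Kiss, Swanepoel and de Wet~\cite{CKSW}. They also showed that four $C^1$ arcs cannot be pairwise strictly antipodal. We prove the corresponding statement for large finite sets, with no smoothness assumption.

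\begin{theorem}\label{thm:antipodal}
There is an integer $t$ for which the graph of strictly antipodal pairs of a finite subset of $\R^3$ never contains a complete $4$-partite graph with parts of size $t$. Hence $\sa(n)=(\frac13+o(1))n^2$.
\end{theorem}

\section{The upper bound in dimension four}

\subsection{The square graph}\label{sec:square}

In this subsection $d\geq4$ is arbitrary. Let $P$ be a cs $d$-polytope with $2n$ vertices. For a vertex $v$, we call $\bar v:=\{v,-v\}$ an \emph{axis}. Antipodal vertices never span an edge. Vertices $u,v$ on different axes span an edge if and only if there is a linear functional $\theta$ with
\[\theta(u)=\theta(v)=1\qquad\text{and}\qquad|\theta(w)|<1\quad\text{for all vertices }w\notin\bar u\cup\bar v.\]
We call $\theta$ a \emph{witness} for the edge.

Since $u$ and $v$ are linearly independent, a witness can be adjusted when the vertices move slightly. Hence a small symmetric perturbation destroys no vertex and no edge. We call $P$ \emph{generic} if, taking one vertex from each axis, all coordinates are algebraically independent. In upper bounds we may assume that $P$ is generic. Then any $d$ vertices on distinct axes are linearly independent, and so are the vertices on any hyperplane $\{\theta=1\}$. In particular, $P$ is simplicial.

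The \emph{square graph} $H=H(P)$ has the axes as its vertices. Two axes $\bar u,\bar v$ are adjacent if $u$ spans an edge with both $v$ and $-v$. Equivalently, the graph of $P$ contains the antipodal $4$-cycle $u,v,-u,-v$. Adjacent axes carry four edges of $P$ and non-adjacent axes carry at most two, so
\begin{equation}\label{eq:count}
f_1(P)\leq n(n-1)+2e(H).
\end{equation}
This is the count of complete cross polytopes from~\cite[Section 3]{HNS}, in the case of graphs.

We use two classical results about a fixed graph $F$ of chromatic number $r+1\geq3$. By the Erd\H os--Stone theorem~\cite{ES}, an $F$-free graph on $n$ vertices has at most $(1-\frac1r+o(1))\frac{n^2}2$ edges. By the Erd\H os--Simonovits stability theorem~\cite{Sim}, if $r=2$ and such a graph has at least $n^2/4$ edges, then it can be made bipartite by deleting $o(n^2)$ edges.

\subsection{Orienting the squares}

For the rest of this section, $P$ is a generic cs $4$-polytope. Fix vertices $b,c$ on different axes, and let $H_{b,c}$ be the subgraph of $H$ induced by the common neighbors of $\bar b$ and $\bar c$.

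For each edge $uv$ of $P$ with $\bar u,\bar v\notin\{\bar b,\bar c\}$, choose a witness $\theta_{u,v}=\theta_{v,u}$ so that
\[\theta_{-u,-v}=-\theta_{u,v}\qquad\text{and}\qquad\theta_{u,v}(b-c)\neq0.\]
This is possible because the witnesses form an open subset of $\{\theta:\theta(u)=\theta(v)=1\}$, and $u,v,b-c$ are linearly independent.

Let $\bar x\bar y$ be an edge of $H_{b,c}$. The four functionals $\pm\theta_{x,y},\pm\theta_{x,-y}$ are the corners of a parallelogram on the boundary of the polar polytope. Its sides lie in the facets dual to $\pm x$ and $\pm y$. This antipodal circle meets the antipodal $2$-sphere $\{\theta(b)=\theta(c)\}$ in a pair of opposite points, and we direct the edge away from the axis whose facets contain them. Explicitly,
\[\bar x\to\bar y\quad\Longleftrightarrow\quad\theta_{x,y}(b-c)\text{ and }\theta_{x,-y}(b-c)\text{ have opposite signs}.\]
The condition does not change if $x$ or $y$ is replaced by its negative. Since $\theta_{y,-x}=-\theta_{x,-y}$, exactly one of $\bar x\to\bar y$ and $\bar y\to\bar x$ holds.

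We say that three distinct axes $\bar x,\bar y,\bar z$, different from $\bar b$ and $\bar c$, \emph{separate} $b$ from $c$ if $b$ and $c$ lie on opposite sides of the hyperplane $\lin(x,y,z)$.

\begin{lemma}\label{lem:gale}
Suppose that $\bar x\to\bar y$ and $\bar x\to\bar z$ in $H_{b,c}$, with $\bar y\neq\bar z$. Fix $x\in\bar x$, and choose $y\in\bar y$ and $z\in\bar z$ so that $\theta_{x,y}(b-c)>0$ and $\theta_{x,z}(b-c)>0$. If $\bar x,\bar y,\bar z$ do not separate $b$ from $c$, then $y$ and $z$ lie on opposite sides of $\lin(x,b,c)$.
\end{lemma}

\begin{proof}
As $b$ and $c$ lie on the same side of $\lin(x,y,z)$, the dependency among the five vectors can be written as
\begin{equation}\label{eq:dep}
\beta b-\gamma c=px+qy+rz,\qquad\beta,\gamma>0,\quad p,q,r\neq0.
\end{equation}
Put $\Delta=|\beta-\gamma|$. We begin with the usual test for faces in a cs Gale diagram~\cite{MS,LN}. The axis $\bar z$ is adjacent to $\bar b$ and to $\bar c$. Evaluating~\eqref{eq:dep} on a witness for the edge joining $\sign(r)z$ to $-b$, and then on a witness for the edge joining $\sign(r)z$ to $c$, gives
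\[|r|+\beta<|p|+|q|+\gamma\qquad\text{and}\qquad|r|+\gamma<|p|+|q|+\beta.\]
Therefore $|p|+|q|-|r|>\Delta$.

Now let $\theta=\theta_{\sign(p)x,\,\sign(q)y}$. Then
\[\theta(\beta b-\gamma c)\geq|p|+|q|-|r|>\Delta.\]
We have $\beta b-\gamma c=\min(\beta,\gamma)(b-c)+\Delta w$ with $w\in\{b,-c\}$, and $|\theta(w)|<1$. Hence $\theta(b-c)>0$.

On the other hand, $\bar x\to\bar y$ and the choice of $y$ imply that $\theta_{x,y}$ and $\theta_{-x,y}=-\theta_{x,-y}$ are positive at $b-c$, while $\theta_{x,-y}$ and $\theta_{-x,-y}$ are negative there. It follows that $q>0$. Exchanging the roles of $y$ and $z$ gives $r>0$. By~\eqref{eq:dep}, the positive combination $qy+rz$ lies in $\lin(x,b,c)$, which proves the claim.
\end{proof}

\begin{corollary}\label{cor:out}
Let $G$ be a subgraph of $H_{b,c}$. For a vertex $\bar x$ of $G$, let $s(\bar x)$ be the number of ordered pairs $(\bar y,\bar z)$ of distinct neighbors of $\bar x$ in $G$ such that $\bar x,\bar y,\bar z$ separate $b$ from $c$. Then
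\[e(G)\leq\sum_{\bar x}\Bigl(2+\sqrt{2s(\bar x)}\Bigr).\]
\end{corollary}

\begin{proof}
Suppose that $\bar x$ has $k\geq2$ out-neighbors in $G$. Choose their representatives as in Lemma~\ref{lem:gale}, and let $k_1$ and $k_2$ count those on the two sides of $\lin(x,b,c)$. By the lemma, any two on the same side contribute to $s(\bar x)$. Hence
\[s(\bar x)\geq k_1^2+k_2^2-k\geq\frac{k^2}2-k\geq\frac{(k-2)^2}{2}.\]
The number of edges is the sum of the out-degrees.
\end{proof}

\begin{corollary}\label{cor:free}
The graph $H$ does not contain $K_{5,5,t}$ for $t=2^{120}+1$.
\end{corollary}

\begin{proof}
Suppose that it does. The ten axes in the two small parts span $\binom{10}3=120$ hyperplanes. Take one vertex from each axis of the large part. Two of these vertices, $b$ and $c$, lie on the same side of every one of the hyperplanes. Corollary~\ref{cor:out}, applied to $G=K_{5,5}$, now gives $25\leq20$.
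\end{proof}

Together with~\eqref{eq:count} and the Erd\H os--Stone theorem, this already gives $M_4(N)\leq(\frac38+o(1))N^2$.

\subsection{The error term}

To make the error linear we need to choose the pair $b,c$ more carefully. We use the $\eps$-net theorem of Haussler and Welzl~\cite{HW} in the following form. For every $\eps>0$ there is $K=K(\eps)$ such that any finite weighted family of linear hyperplanes in $\R^4$, of total weight $W$, has a subfamily of size at most $K$ with this property: any two points that are strictly separated by hyperplanes of total weight greater than $\eps W$ are strictly separated by a member of the subfamily. The theorem applies because the ranges $\{\varphi:\varphi(b)\varphi(c)<0\}$ have bounded VC-dimension.

\begin{lemma}\label{lem:degree}
If $n$ is sufficiently large, then $H$ has a vertex of degree at most $n/2+240$.
\end{lemma}

\begin{proof}
We may assume that all degrees are at least $n/2$, so that $e(H)\geq n^2/4$. Let $(A,B)$ be a maximum cut of $H$, with $|B|\leq|A|$. By Corollary~\ref{cor:free} and stability, the cut has at least $n^2/4-o(n^2)$ edges. Thus $|A|$ and $|B|$ are both $(\frac12+o(1))n$, and only $o(n^2)$ pairs in $A\times B$ are non-adjacent.

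Call an axis of $A$ \emph{typical} if it is adjacent to at least $\frac56$ of $B$. For large $n$ there are at least $n/3$ typical axes. Since the cut is maximum, every axis of $A$ has at least $n/4\geq|B|/2$ neighbors in $B$. Let $G$ be the graph on $A$ formed by the edges of $H$ inside $A$ that have a typical endpoint, and put $m=e(G)$. The two endpoints of any edge of $G$ have at least $|B|/3$ common neighbors in $B$.

We claim that $m\leq40n$. This suffices: some typical axis then has at most $2m/(n/3)\leq240$ neighbors in $A$, and it has at most $|B|\leq n/2$ other neighbors.

For each $\bar x\in A$ and each ordered pair $(\bar y,\bar z)$ of distinct neighbors of $\bar x$ in $G$, take the hyperplane $\lin(x,y,z)$ with weight $1/\deg_G(\bar x)$. The total weight is at most $2m$. Apply the $\eps$-net theorem with $\eps=1/3200$. Represent each axis of $B$ by one of its vertices, and divide $B$ into at most $2^K$ classes according to the sides of the hyperplanes of the net. Two vertices in one class are separated by hyperplanes of total weight at most $2\eps m$.

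Choose $b$ uniformly from $B$, and then $c$ uniformly from the class of $b$. If $B_e\subset B$ is the set of common neighbors of the endpoints of an edge $e$ of $G$, then by convexity
\[\mathbb P(b,c\in B_e)=\sum_{\text{classes }S}\frac{|S|}{|B|}\left(\frac{|B_e\cap S|}{|S|}\right)^2\geq\left(\frac{|B_e|}{|B|}\right)^2\geq\frac19.\]
Also, $\mathbb P(b=c)\leq2^K/|B|=o(1)$. So for large $n$ there are distinct $b,c$ in one class such that at least $m/10$ edges of $G$ belong to $H_{b,c}$.

Apply Corollary~\ref{cor:out} to the graph formed by these edges. The choice of classes gives $\sum s(\bar x)/\deg_G(\bar x)\leq2\eps m$. By the Cauchy--Schwarz inequality,
\[\frac m{10}\leq2n+\Biggl(\sum_{\bar x}\frac{2s(\bar x)}{\deg_G(\bar x)}\Biggr)^{1/2}\Biggl(\sum_{\bar x}\deg_G(\bar x)\Biggr)^{1/2}\leq2n+m\sqrt{8\eps}=2n+\frac m{20}.\]
Hence $m\leq40n$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:four}]
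Let $h(n)$ be the maximum of $e(H(P))$ over generic cs $4$-polytopes with $n$ axes. For $n\geq5$, deleting an axis leaves a generic cs $4$-polytope, and every edge between remaining vertices is still an edge. Lemma~\ref{lem:degree} therefore gives $h(n)\leq h(n-1)+n/2+240$ for large $n$. It follows that $h(n)\leq n^2/4+O(n)$. By~\eqref{eq:count},
\[M_4(N)\leq\frac32n^2+O(n)=\frac38N^2+O(N).\qedhere\]
\end{proof}

\section{Tangent systems}

\subsection{From tangent systems to polytopes}

As in~\cite{BLN1,BLN2}, we place clusters of vertices on short arcs. Here the arcs are built from the tangent system itself.

It is useful to allow clusters that consist of a single point. An \emph{extended tangent system} is a list of at least two pairs $(a_i,u_i)$, with $a_i\neq0$ and possibly $u_i=0$, which satisfies~\eqref{eq:system} and in which the nonzero vectors among $a_i,u_i,a_j,u_j$ are linearly independent for all $i\neq j$.

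\begin{lemma}\label{lem:construct}
Let $(a_i,u_i)_{i\leq r}$ be an extended tangent system in $\R^d$, $d\geq4$. Let $m_1,\ldots,m_r$ be positive integers with sum $n\geq d$, where $m_i=1$ whenever $u_i=0$. Then there is a simplicial cs $d$-polytope with $2n$ vertices and at least $\binom{2n}2-\sum_im_i^2$ edges.
\end{lemma}

\begin{proof}
We may choose the functionals so that $\theta_{ji}^\eps=\eps\theta_{ij}^\eps$. Fix $i$ with $u_i\neq0$, and put
\[L_i=\{\theta:\theta(a_i)=1,\ \theta(u_i)=0\},\qquad K_i=\{\theta\in L_i:|\theta(a_k)|<1\text{ for all }k\neq i\}.\]
The affine space $L_i$ has dimension $d-2\geq2$. The set $K_i$ is open in $L_i$, and it contains the midpoint of $\theta_{ij}^+$ and $\theta_{ij}^-$ for any $j\neq i$. Its closure contains the finite set $\Theta_i=\{\theta_{ij}^\eps:j\neq i,\ \eps=\pm1\}$.

We claim that $K_i\not\subset\conv\Theta_i$. Otherwise the closure of $K_i$ would be a polytope whose vertices all belong to $\Theta_i$. But a vertex satisfies at least two of the equations $\theta(a_k)=\pm1$ with $k\neq i$, and a member of $\Theta_i$ satisfies only one.

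Choose $\theta_i\in K_i\setminus\conv\Theta_i$. Every affine function on $L_i$ is evaluation at some vector. So there is a vector $w_i$ with $\theta_i(w_i)=0$ and $\theta(w_i)>0$ for all $\theta\in\Theta_i$. There is also a vector $z_i$ with $\theta_i(z_i)=0$ such that $\theta\mapsto(\theta(w_i),\theta(z_i))$ maps $L_i$ onto $\R^2$. Put
\[g_i(t)=t^2w_i+t^3z_i+t^4a_i.\]
For sufficiently small $\eta>0$, the following statements hold.
\begin{itemize}
\item[(a)] For every $\theta\in\Theta_i$, the function $t\mapsto\theta(g_i(t))$ is strictly convex on $(-\eta,\eta)$.
\item[(b)] For all $s,s'\in(-\eta,\eta)$ there is $\theta\in K_i$ such that $\theta(g_i(t))-(t-s)^2(t-s')^2$ is an affine function of $t$.
\end{itemize}
For (b), note that the coefficients of $t^2$ and $t^3$ in $(t-s)^2(t-s')^2$ are $O(\eta)$, and that the image of $K_i$ in $\R^2$ is a neighborhood of the origin.

Fix a set $T_i\subset(-\eta,\eta)$ of size $m_i$. If $u_i=0$, put $g_i=0$ and $T_i=\{0\}$. For small $\delta>0$, define
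\[v_i(t)=a_i+\delta t\,u_i-\delta^2g_i(t),\qquad A_i=\{v_i(t):t\in T_i\},\qquad V=\bigcup_i(A_i\cup-A_i).\]
If $\theta(a_i)=1$ and $\theta(u_i)=\xi(a_i)=0$, then the functional $\psi=\theta+\delta\xi+\delta^2\zeta$ satisfies
\begin{equation}\label{eq:expand}
\psi(v_i(t))=1+\delta^2\bigl(\zeta(a_i)+t\,\xi(u_i)-\theta(g_i(t))\bigr)+O(\delta^3).
\end{equation}
We use this to find two families of edges of $\conv V$.

First consider $v_i(s)$ and $\eps v_j(s')$ with $i\neq j$, and take $\theta=\theta_{ij}^\eps$. By (a), we can choose $\zeta(a_i)$ and $\xi(u_i)$ so that the coefficient of $\delta^2$ in~\eqref{eq:expand} vanishes at $t=s$ and is negative elsewhere on $T_i$. (If $u_i=0$, take $\zeta(a_i)=0$.) Since $\eps\theta\in\Theta_j$ when $u_j\neq0$, we can do the same for $\eps\psi$ on $A_j$ at $t=s'$. These choices are compatible, by linear independence. Adding a functional of norm $O(\delta^3)$ makes $\psi$ exactly $1$ at the two chosen points, and leaves it less than $1$ on the rest of $A_i\cup\eps A_j$. At every other point of $V$, the value of $\psi$ tends to a number less than $1$ as $\delta\to0$. So the two points span an edge.

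Next consider $v_i(s)$ and $v_i(s')$ with $s\neq s'$, and take $\theta$ from (b). We can choose $\zeta(a_i)$ and $\xi(u_i)$ so that the coefficient of $\delta^2$ equals $-(t-s)^2(t-s')^2$. To make $\psi$ exactly $1$ at both points, we add a functional of norm $O(\delta^2)$ whose value at $a_i$ is $O(\delta^3)$. This changes the values on $A_i$ by $O(\delta^3)$. As $\theta\in K_i$, we again obtain a witness.

Thus, for small $\delta$, the set $V$ consists of $2n$ vertices, and every pair spans an edge except possibly the pairs in $A_i\times(-A_i)$. A small generic perturbation makes the polytope $d$-dimensional and simplicial.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:four}]
In $\R^4$, take $(a_1,u_1)=(e_1,e_2)$, $(a_2,u_2)=(e_3,e_4)$, and
\[a_3=(\tfrac14,1,\tfrac14,1),\qquad a_4=(-\tfrac14,1,\tfrac14,-1),\qquad u_3=u_4=0.\]
The independence conditions are clear. We verify~\eqref{eq:system}, writing functionals as row vectors.
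\begin{itemize}
\item For the pair $\{1,2\}$ use $(1,0,\eps,0)$. For the pair $\{3,4\}$ use $(0,1,0,0)$ and $(0,0,0,1)$.
\item For $\{1,3\}$ and $\{1,4\}$ use $\theta=(\eps,0,\frac12,\rho)$. Here $\theta(a_3+a_4)=\frac14$. Choosing $\rho$ so that one of $\theta(a_3),\theta(a_4)$ equals $1$ makes the other equal to $-\frac34$.
\item For $\{2,3\}$ and $\{2,4\}$ use $\theta=(\frac12,\rho,\eps,0)$ and $\theta=(-\frac12,\rho,\eps,0)$, respectively. Here $\theta(a_3-a_4)=\pm\frac14$. Choosing $\rho$ so that the larger of $\theta(a_3),\theta(a_4)$ equals $1$ makes the other equal to $\frac34$.
\end{itemize}
Apply Lemma~\ref{lem:construct} with $m_1=\lfloor\frac{n-2}2\rfloor$, $m_2=\lceil\frac{n-2}2\rceil$ and $m_3=m_4=1$. The number of edges is at least
\[\binom{2n}2-\left\lceil\frac{(n-2)^2}2\right\rceil-2=\left\lfloor\frac{3n^2}2\right\rfloor+n-4.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:faces}]
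Every $4$-polytope satisfies $f_2\geq2f_3$ and $f_0-f_1+f_2-f_3=0$. Hence $f_3\leq f_1-f_0$ and $f_2\leq2(f_1-f_0)$, with equality for simplicial polytopes. The polytopes just constructed are simplicial, so the claim follows from Theorem~\ref{thm:four}.
\end{proof}

\subsection{From polytopes to tangent systems}

The next lemma finds a tangent direction in each of several large clusters. Its proof combines Ramsey's theorem with the argument behind Gale's evenness criterion.

We use the product Ramsey theorem~\cite{GRS}: if the $r$-tuples $(T_1,\ldots,T_r)$ of $3$-element subsets $T_i\subset A_i$ are colored with a bounded number of colors, and the sets $A_i$ are large enough, then there are $4$-element subsets of the $A_i$ on which the coloring is constant. The \emph{order type} of a labeled point set in $\R^d$ records the orientation of every $(d+1)$-tuple. For a full-dimensional set, it determines which subsets are affinely independent and which are cut out by faces of the convex hull.

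\begin{lemma}\label{lem:flatten}
For all $d\geq4$ and $r\geq2$ there is an integer $t$ with the following property. Let $P$ be a cs $d$-polytope, let $A_1,\ldots,A_r$ be sets of $t$ vertices lying on $rt$ distinct axes, and let $\Sigma\subset\{\pm1\}$. Suppose that, for all $i\neq j$ and $\eps\in\Sigma$,
\begin{itemize}
\item[(i)] every point of $A_i$ spans an edge with every point of $\eps A_j$;
\item[(ii)] the vertices of $P$ on any hyperplane $\{\theta=1\}$ that meets both $A_i$ and $\eps A_j$ are linearly independent.
\end{itemize}
Then there are $a_i,a_i'\in A_i$ such that, with $u_i=a_i'-a_i$, for all $i\neq j$ and $\eps\in\Sigma$ the vectors $a_i,u_i,a_j,u_j$ are linearly independent and~\eqref{eq:system} has a solution.
\end{lemma}

\begin{proof}
Fix a set $E$ of $d$ linearly independent vertices, and remove the points of $\pm E$ from the sets $A_i$. Order each $A_i$. Color $(T_1,\ldots,T_r)$ by the order type of $\pm(E\cup T_1\cup\cdots\cup T_r)$, labeled according to these orders. We obtain points $a_i^1<a_i^2<a_i^3<a_i^4$ in each $A_i$ on which the coloring is constant. Put $a_i=a_i^1$ and $a_i'=a_i^2$.

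Fix $i\neq j$ and $\eps\in\Sigma$, and let
\[R=\pm E\cup\{\pm a_k:k\neq i,j\},\qquad Q=\conv\bigl(R\cup\{a_i^1,a_i^2,a_i^3\}\cup\eps\{a_j^1,a_j^2,a_j^3\}\bigr).\]
The origin is an interior point of $Q$. By (i), the points $a_i^2$ and $\eps a_j^2$ span an edge of $Q$. Let $F$ be a facet of $Q$ containing this edge. By (ii), $F$ is a simplex.

We claim that $F$ contains $a_i^1$ or $a_i^3$. Suppose not, and let $S$ list the $d-1$ vertices of $F$ other than $a_i^2$. None of them belongs to $\pm A_i$. Comparing $T_i=\{a_i^1,a_i^2,a_i^3\}$ with $T_i=\{a_i^2,a_i^3,a_i^4\}$ shows that $(S,a_i^1,a_i^2)$ and $(S,a_i^2,a_i^3)$ have the same orientation. Then $a_i^1$ and $a_i^3$ lie strictly on opposite sides of the hyperplane of $F$, which is impossible. In the same way, $F$ contains $\eps a_j^1$ or $\eps a_j^3$.

Hence, for some $p,q\in\{1,2\}$, the set $Y_{p,q}=\{a_i^p,a_i^{p+1},\eps a_j^q,\eps a_j^{q+1}\}$ spans a tetrahedral face of $Q$, and therefore of $\conv(R\cup Y_{p,q})$. The configurations $R\cup Y_{p,q}$ and $R\cup Y_{1,1}$ have the same order type. So $Y_{1,1}$ is affinely independent, and some linear functional equals $1$ on $Y_{1,1}$ and is less than $1$ on $R$. This functional solves~\eqref{eq:system}. The points of $Y_{1,1}$ are linearly independent because they lie on a hyperplane that avoids the origin.
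\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Write $\omega=\omega_d$. It is finite and at least $2$, by the bounds on $\omega_d$ in Proposition~\ref{prop:omega}, which are proved independently below. Lemma~\ref{lem:construct}, with cluster sizes as equal as possible, gives
\[M_d(N)\geq\binom N2-\frac{n^2}\omega-O_d(1)=\Bigl(1-\frac1{2\omega}-o(1)\Bigr)\binom N2.\]

Conversely, let $P$ be generic, and take $t$ from Lemma~\ref{lem:flatten} with $r=\omega+1$. Condition (ii) holds automatically. If $H(P)$ contained a complete $r$-partite graph with parts of size $t$, the lemma with $\Sigma=\{\pm1\}$ would produce a tangent system of size $\omega+1$. So the Erd\H os--Stone theorem and~\eqref{eq:count} give
\[f_1(P)\leq n^2+\Bigl(1-\frac1\omega+o(1)\Bigr)n^2=\Bigl(1-\frac1{2\omega}+o(1)\Bigr)\binom N2.\qedhere\]
\end{proof}

\subsection{The size of a tangent system}

\begin{proof}[Proof of Proposition~\ref{prop:omega}]
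The upper bound is the volume argument of Danzer and Gr\"unbaum~\cite{DG}. Given a tangent system of size $r\geq2$, let $Q=\conv\{\pm a_i\}$ and $k=\dim Q\leq d$. For any two distinct points $u,v\in\{\pm a_i\}$, some functional equals $1$ at $u$, equals $-1$ at $v$, and maps $Q$ into $[-1,1]$. Thus the $2r$ bodies $\frac12(Q+u)\subset Q$ have disjoint relative interiors, and $2r\leq2^k$.

Novik~\cite{NovAcute} proved that for every $k\geq2$ there is a $2$-neighborly cs $k$-polytope with $2^{k-1}+2$ vertices. Take $k=d-2$, and let $a_1,\ldots,a_r\in\R^{d-2}\times\{0\}$ represent the axes of this polytope, so that $r=2^{d-4}+1$. Choose pairwise independent vectors $u_i\in\{0\}\times\R^2$. The witnesses for the edges, extended by zero on $\{0\}\times\R^2$, satisfy~\eqref{eq:system}.

For $d=5$, index the coordinates by $\mathbb Z/5\mathbb Z$ and let $a_i=e_i$. Let $u_i$ be the $i$th cyclic shift of $u_0$, where
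\[u_0=(1,2,-4,-4,2),\qquad u_1=(2,1,2,-4,-4),\qquad u_2=(-4,2,1,2,-4).\]
By symmetry, it suffices to check the pairs $\{0,1\}$ and $\{0,2\}$. In each case the two vectors $u_i$ remain independent after the two coordinates of the pair are deleted. The required functionals are
\[\theta_{01}^+=(1,1,\tfrac12,\tfrac12,\tfrac12),\qquad\theta_{01}^-=(1,-1,-\tfrac16,0,\tfrac16),\]
\[\theta_{02}^+=(1,\tfrac34,1,-\tfrac34,-\tfrac34),\qquad\theta_{02}^-=(1,0,-1,\tfrac56,-\tfrac56).\]
The estimates for $\pi_d$ now follow from Theorem~\ref{thm:limit}.
\end{proof}

\section{Strictly antipodal pairs}

We first rule out four clusters with tangent directions. This is an infinitesimal counterpart of the theorem on $C^1$ arcs in~\cite{CKSW}, and we give a direct proof.

\begin{lemma}\label{lem:foursegments}
Let $a_1,\ldots,a_4,u_1,\ldots,u_4\in\R^3$, and suppose that any three of the $u_i$ are linearly independent. It is impossible that for all $i\neq j$ some linear functional $\varphi$ vanishes at $u_i$ and $u_j$ and satisfies $\varphi(a_i)>\varphi(a_k)>\varphi(a_j)$ for both $k\neq i,j$.
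\end{lemma}

\begin{proof}
Suppose that these functionals exist. Multiplying the $u_i$ by nonzero scalars, we may assume that $u_1+u_2+u_3+u_4=0$. The functional for the pair $i,j$ is proportional to $\nu_{ij}=u_i\times u_j$. Put $D_{ij}=\langle\nu_{ij},a_i-a_j\rangle$, so that $D_{ij}=D_{ji}\neq0$. The hypothesis says that, for $k\neq i,j$,
\[\langle\nu_{ij},a_i-a_k\rangle=t_{ij}^kD_{ij},\qquad\text{where }0<t_{ij}^k<1\text{ and }t_{ij}^k+t_{ji}^k=1.\]
We have $\sum_{j\neq i}\nu_{ij}=0$. Taking the inner product with $a_i-a_k$ gives
\begin{equation}\label{eq:widths}
D_{ik}+t_{ij}^kD_{ij}+t_{il}^kD_{il}=0\qquad\text{whenever }\{i,j,k,l\}=\{1,2,3,4\}.
\end{equation}
After relabeling, and changing the signs of all $D_{ij}$ if necessary, we may assume that $D:=-D_{12}=\max|D_{ij}|$.

Take $(i,k)=(1,2)$ in~\eqref{eq:widths}. It gives $D=t_{13}^2D_{13}+t_{14}^2D_{14}$, where the superscripts are indices. By the maximality of $D$, both $D_{13}$ and $D_{14}$ are positive, and then $D<D_{13}+D_{14}$. In the same way $D_{23}$ and $D_{24}$ are positive, and $D<D_{23}+D_{24}$.

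For $k\in\{3,4\}$, equation~\eqref{eq:widths} now gives $t_{12}^kD>D_{1k}$ and $t_{21}^kD>D_{2k}$. Hence $D>D_{1k}+D_{2k}$. Summing over $k$, we obtain $2D>D_{13}+D_{14}+D_{23}+D_{24}>2D$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:antipodal}]
Take $t$ from Lemma~\ref{lem:flatten} with $d=r=4$. Suppose that $X_1,\ldots,X_4$ are disjoint sets of size $t$ such that any two points from different sets are strictly antipodal in $X=\bigcup X_i$. Strict antipodality survives small perturbations, so we may assume that the coordinates of the points of $X$ are algebraically independent.

Let $A_i=X_i\times\{1\}$, and let $P=\conv\bigl(\pm(X\times\{1\})\bigr)\subset\R^4$. If $x$ and $y$ are strictly antipodal, some affine function equals $1$ at $x$, equals $-1$ at $y$, and has absolute value less than $1$ on the rest of $X$. So $(x,1)$ and $-(y,1)$ span an edge of $P$. This is condition (i) of Lemma~\ref{lem:flatten} for $\Sigma=\{-1\}$.

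For condition (ii), suppose that an affine function equals $1$ on $F\subset X$ and $-1$ on $G\subset X$, where both sets are nonempty. Its linear part is nonzero, and it vanishes on the differences within $F$ and within $G$. By genericity, $(|F|-1)+(|G|-1)\leq2$. Hence $F\cup G$ is affinely independent, and its lift to $\R^4$ is linearly independent.

Lemma~\ref{lem:flatten} now provides points $a_i\in X_i$ and differences $u_i$ of two points of $X_i$. Any three of the $u_i$ are independent, by genericity. The linear parts of the functionals in~\eqref{eq:system} contradict Lemma~\ref{lem:foursegments}. This proves the first assertion, and the Erd\H os--Stone theorem gives $\sa(n)\leq(\frac13+o(1))n^2$.

For completeness, we recall the matching construction. Consider the arc $\gamma_1(s)=(s,1-s^2,s^2-1)$, with $|s|$ small, and its images $\gamma_2(s)=(s^2-1,s,1-s^2)$ and $\gamma_3(s)=(1-s^2,s^2-1,s)$ under cyclic shifts of the coordinates. For small $p$ and $q$, the functional $px_1+qx_2+x_3$ has a strict minimum near $-1$ on $\gamma_1$, at $s=-p/(2-2q)$. It has a strict maximum near $1$ on $\gamma_2$, at $s=q/(2-2p)$, and it is close to $0$ on $\gamma_3$. These two parameter values can be prescribed arbitrarily near $0$. By symmetry, if the arcs are short enough, any two points on different arcs are strictly antipodal. Distributing $n$ points evenly among the arcs gives $\lfloor n^2/3\rfloor$ pairs.
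\end{proof}

\paragraph{Disclosure of AI use.} This paper was written by a language model. None of the proofs depends on machine computation.

\end{document}
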